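# Deterministic Weighted All-Pairs Shortest Paths in $O(n\log n)$ CONGEST Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic CONGEST algorithm that computes exact all-pairs shortest paths in a weighted directed graph in $O(n\log n)$ rounds. Zero and negative weights are allowed, and the bound does not depend on the distances. The best previous deterministic bound was $\tilde O(n^{4/3})$, and a deterministic near-linear algorithm was an open problem. The new bound is within a factor $O(\log n)$ of the known lower bound.

## 1. Introduction

We use the standard CONGEST model. The network is a connected simple undirected graph $N=(V,E)$ with $n$ nodes, which have distinct $O(\log n)$-bit identifiers. In each round a node may send $O(1)$ words of $O(\log n)$ bits over each incident link.

The input is a weighted digraph $G$ on $V$. Each arc lies on a link and is known to its endpoints. An undirected edge is treated as two opposite arcs. In the all-pairs shortest paths problem (APSP), every node must learn its distance from every other node.

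### Previous results

Agarwal and Ramachandran [1] gave a deterministic algorithm with $2n\sqrt\Delta+2n$ rounds for nonnegative integer weights and distances at most $\Delta$. The table lists the other main bounds. Here $W$ is the largest weight.

| Reference | Rounds | Type |
|---|---|---|
| Huang, Nanongkai, Saranurak [10] | $\tilde O(n^{5/4})$ | randomized |
| Bernstein, Nanongkai [6] | $\tilde O(n)$ | randomized |
| Ghaffari, Trygub [8] | $\tilde O(n)$ | randomized, undirected |
| Agarwal, Ramachandran, King, Pontecorvi [4] | $\tilde O(n^{3/2})$ | deterministic |
| Agarwal, Ramachandran [2] | $\tilde O(n\Delta^{1/3})$, $\tilde O(W^{1/4}n^{5/4})$ | deterministic |
| Agarwal, Ramachandran [3] | $\tilde O(n^{4/3})$ | deterministic |
| Censor-Hillel, Khoury, Paz [7] | $\Omega(n)$ | lower bound |
| **This paper** | $O(n\log n)$ | **deterministic** |

Both [6] and [8] state the existence of a deterministic $\tilde O(n)$-round algorithm as an open problem.

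### The new result

**Theorem 1.** Suppose $G$ has integer weights of $O(\log n)$ bits and no negative cycle. There is a deterministic CONGEST algorithm with $O(n\log n)$ rounds after which every node knows its exact distance to and from every other node. For each finite distance it also knows the first arc of a shortest path and the last arc of a shortest path. All local computation takes polynomial time.

The algorithm only adds, subtracts and compares weights. The round bound therefore also holds for real weights in the model of [3, 6], where a word can hold a weight or a distance.

Theorem 1 improves the APSP bound of [1] whenever $\Delta=\omega(\log^2 n)$, and it improves [3] by a polynomial factor. To our knowledge it also improves the known randomized bounds. For example, the analysis in [6] already allows $\log^2 n$ messages per link for each source in a single filtered broadcast.

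We use two features of the standard model that [1] and [6] do not need: links work in both directions, and a node may send different messages on different links. Section 5 discusses the hop-bounded problem that is also considered in [1].

### Approach and credit

We split the network into parts of size at most $3n/4$ and solve APSP recursively inside each part. Shortest paths that cross between parts are preserved by a subgraph $G'$. It consists of the crossing arcs and the shortest-path trees of their endpoints inside the parts. This step is related to the observation in [7] that the two-party framework cannot give a superlinear lower bound for APSP.

The main new step is to choose the partition so that **one node can collect all of $G'$** in $O(n\log n)$ rounds, even though $G'$ may be dense. That node simulates a randomized APSP algorithm on $G'$, finds choices for which it succeeds, and announces a short description of them.

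The randomized algorithm is a refinement of the filtered broadcast of Bernstein and Nanongkai [6]. It also uses random delays [11] and hitting sets for paths [18]. The short description comes from Nisan's generator [13]. Other borrowed ideas are credited where they appear.

## 2. Reduction to two propositions

Logarithms are base 2, and $L=\lceil\log n\rceil$. We assume that $n$ exceeds a suitable constant, since otherwise all nodes can learn the whole input in $O(1)$ rounds.

We use two standard facts [14].

- In $O(n)$ rounds the nodes can build a rooted spanning tree, all learn it, and rename themselves $1,\dots,n$.
- On a rooted tree with at most $n$ nodes, any $m$ words can be *announced* to all its nodes in $O(n+m)$ rounds.

Every subroutine below has an explicit round bound, so nodes synchronize by waiting. Nodes that perform the same local computation break ties in the same way.

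**Lengths.** An arc of weight $w$ gets the *length* $(w,1,0)$. Lengths are added coordinatewise and compared lexicographically. The third coordinate is used only in Section 4.4. Every cycle has positive length, so shortest walks are simple paths.

Let $d(u,v)$ be the minimum length of a $u$–$v$ path, and let $\operatorname{hop}(u,v)$ be its second coordinate. Both are $\infty$ if there is no path. The first coordinate of $d(u,v)$ is the ordinary distance.

**Full solutions.** The network has a *full solution* for a digraph if the following hold for all $s,v$.

- Both $s$ and $v$ know $d(s,v)$.
- If $s\ne v$ and $d(s,v)<\infty$, then $s$ and $v$ agree on an arc $\operatorname{first}(s,v)$ that begins some shortest $s$–$v$ path. They also agree on an arc $\operatorname{last}(s,v)$ that ends some shortest $s$–$v$ path.

**Boundaries.** Given a partition of $V$, let $Y(v)$ be the part containing $v$. Let $\operatorname{out}(v)$ be the number of links from $v$ to other parts. Call $v$ a *boundary node* if $\operatorname{out}(v)>0$, and put
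$$
\operatorname{need}(v)=\begin{cases}\operatorname{out}(v)+|Y(v)|&\text{if $v$ is a boundary node,}\\0&\text{otherwise.}\end{cases}
$$
Since $N$ is simple, $\operatorname{need}(v)\le n$. A *record* is a string of $O(1)$ words.

**Proposition 2 (gathering).** In $O(n\log n)$ rounds one can deterministically compute a node $r$ and a partition of $V$ into parts of size at most $3n/4$, both known to all nodes, with the following property. If each node $v$ is later given at most $\operatorname{need}(v)$ records, then all records can be delivered to $r$ in $O(n\log n)$ rounds.

**Proposition 3 (APSP with a coordinator).** Let $G'$ be an input digraph without negative cycles. Suppose that each node knows its incident arcs and that one node $r$ knows all of $G'$. Then a full solution for $G'$ can be computed deterministically in $O(n\log n)$ rounds.

Local computation is polynomial in both propositions.

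**Proof of Theorem 1.** We compute a full solution recursively.

Apply Proposition 2. For every part $Y$, compute a full solution for $G[Y]$ by recursing on the connected components of $N[Y]$. These components are disjoint, so the calls run in parallel. Announce the set of boundary nodes.

For a boundary node $b\in Y$, let $T_b$ consist of all arcs $\operatorname{first}(s,b)$ and $\operatorname{last}(b,v)$ in the solution for $G[Y]$. An arc $\operatorname{first}(s,b)=(s,u)$ has length $d_{G[Y]}(s,b)-d_{G[Y]}(u,b)$. Such arcs cannot form a cycle, because cycles have positive length. Following them from $s$ therefore gives a shortest $s$–$b$ path of $G[Y]$. The same argument applies to the last arcs.

Thus $T_b$ preserves all distances of $G[Y]$ to and from $b$. Node $b$ knows the arcs of $T_b$, and it obtains their weights as differences of distances.

Let $G'$ be the union of all the sets $T_b$ and all arcs between different parts. Each arc of $G'$ is known to be in $G'$ by one of its endpoints, which tells the other. A boundary node $b\in Y$ has at most $2|Y|+2\operatorname{out}(b)=2\operatorname{need}(b)$ arcs to report. So Proposition 2 delivers $G'$ to $r$, and Proposition 3 then gives a full solution for $G'$.

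We claim that
$$
d_G(s,v)=\min\{d_{G'}(s,v),\ d_{G[Y(s)]}(s,v)\},\tag{1}
$$
where the second term is $\infty$ if $v\notin Y(s)$. Both terms are distances in subgraphs of $G$, so neither is smaller than $d_G(s,v)$.

Now take a shortest $s$–$v$ path. If it stays in one part, the second term equals its length. Otherwise, each maximal subpath inside a part starts or ends at a boundary node $b$. Replace that subpath by a path in $T_b$ that is no longer. The result is a walk in $G'$, which proves (1).

Both $s$ and $v$ know both terms of (1). They take the first and last arcs from the subgraph attaining the minimum, preferring $G'$ in a tie. This is a full solution for $G$.

The number of rounds satisfies $T(n)\le T(\lfloor3n/4\rfloor)+O(n\log n)$. Hence $T(n)=O(n\log n)$. ∎

## 3. Proof of Proposition 2

This section concerns only the unweighted network. For $X\subseteq V$, let $c(X)$ be the number of links with exactly one endpoint in $X$.

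### 3.1 Pieces that are known to their own nodes

The construction peels off spanning forests, as in sparse connectivity certificates [12]. Earlier forests then carry the description of later ones.

**Lemma 4.** In $O(n\log n)$ rounds, $E$ can be partitioned into layers $E_0,E_1,\dots$, empty for $j>\log n$, with the following properties. Let $c_j(X)$ count the links of $E_0\cup\dots\cup E_j$ that cross $X$.

1. $|E_j|\le3\cdot2^jn$.
2. If $c_j(X)<2^j$, then $c(X)=c_j(X)$.
3. For each $j$, every node knows its entire connected component in $(V,E_j)$.

**Proof.** Put $R_1=E$, and perform the following for $i=1,\dots,n$.

- Call a node *light* if its degree in $R_i$ is less than $i$.
- Let $D_i$ be the set of links of $R_i$ with two light endpoints, and let $Q_i=R_i\setminus D_i$.
- Compute a rooted spanning tree of each component of $Q_i$, and call the resulting forest $F_i$.
- Put $R_{i+1}=Q_i\setminus F_i$.

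All nodes are light in step $n$, so every link is eventually removed. Let $E_j$ be the union of $D_i\cup F_i$ over the steps with $2^j\le i<2^{j+1}$.

*Time.* Each link of $Q_i$ has an endpoint with at least $i$ neighbors in $Q_i$. On a shortest path of $Q_i$ with $\ell$ links, choose such an endpoint from every fourth link. The $\lceil\ell/4\rceil$ chosen nodes are at pairwise distance at least 3, so their neighborhoods are disjoint. Hence $\ell\le4n/i$.

We can therefore build $F_i$ by flooding the minimum identifier for $\lceil 4n/i\rceil$ rounds. Each non-root takes as its parent a neighbor from which it first heard the final minimum. The total time is $\sum_iO(n/i)=O(n\log n)$.

*Property 1.* Assign each forest link to its child endpoint, and each link of $D_i$ to its smaller endpoint. In layer $j$, a node is assigned at most $2^j$ forest links. When it is first light during the steps of this layer, it has fewer than $2^{j+1}$ links left. So it is assigned at most $3\cdot2^j$ links of $E_j$ in total.

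*Property 2.* Suppose a link of a layer after $E_j$ crosses $X$. This link belongs to $Q_i$ for every $i\le2^j$. Each of the disjoint forests $F_1,\dots,F_{2^j}$ connects its endpoints, and so contains a link crossing $X$. Thus $c_j(X)\ge2^j$.

*Property 3.* Announce $E_0$ to the whole network. For $j\ge1$, use the $2^{j-1}$ forests $F_i$ with $2^{j-1}\le i<2^j$. Each node divides its assigned links of $E_j$ among these forests, at most six per forest, and announces them in its tree of that forest.

All forests are link-disjoint, and each serves only one layer. So all these announcements together take $O(n)$ rounds. For each such $i$ we have $E_j\subseteq Q_i$, so each component of $E_j$ lies inside one tree of $F_i$. Every node therefore receives all links of its component. ∎

Call the components of the layers *pieces*. We use the following consequence of the theorem of Batson, Spielman and Srivastava [5].

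> Given an undirected graph on $m$ nodes, one can find in deterministic polynomial time a positively weighted subgraph with $O(m)$ edges in which every cut has weight between one and two times its original size.

Apply this locally to each piece $P$, and round the weights up to integers. Rounding adds at most the original size of a cut to its weight. We obtain a graph $H_P$ whose cuts have weight between one and three times their size in $P$. In particular, its edge weights are at most $3n$.

The smallest node of each piece announces $H_P$, labelled by its layer. There are $O(n)$ such edges per layer, so this takes $O(n\log n)$ rounds.

Let $H_j$ be the union of the graphs $H_P$ in layers $0,\dots,j$, and let $H$ be the union over all layers. All nodes know these graphs. Their cut functions $\tilde c_j$ and $\tilde c$ satisfy
$$
c_j\le\tilde c_j\le3c_j,\qquad c\le\tilde c\le3c.\tag{2}
$$

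### 3.2 The coordinator and an initial partition

The next proof uses a Lagrangian relaxation of size-bounded cuts [9] and an uncrossing argument as in [17].

**Lemma 5.** From $H$ one can compute in polynomial time an integer $\beta\le12n$, a node $r$ and a partition of $V$ such that:

1. Every part $Y$ has $|Y|\le n/2$ and $c(Y)\le\beta$.
2. Every $Z\subseteq V\setminus\{r\}$ with $c(Z)\le\beta/12$ has $|Z|\le3n/4$.

**Proof.** Call $\beta>0$ *good* if every node $v$ lies in a set $X$ with
$$
\tilde c(X)+2\beta|X|/n\le\beta.\tag{3}
$$
For each $v$, one minimum cut computation minimizes the left side: join every node to a new sink with capacity $2\beta/n$, and separate $v$ from the sink.

The value 1 is not good. Indeed, $X=V$ gives 2 on the left, and every other nonempty $X$ has $\tilde c(X)\ge1$. Every $\beta\ge6n$ is good, by taking singletons. Let $\beta$ be the smallest good value among $1,2,4,\dots$, so that $2\le\beta\le12n$.

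Since $\beta/2$ is not good, there is a node $r$ such that
$$
\tilde c(X)+\beta|X|/n>\beta/2\qquad\text{for all }X\ni r.
$$
For $Z$ as in item 2, take $X=V\setminus Z$. By (2), $\tilde c(X)\le\beta/4$. Hence $|X|>n/4$, which proves item 2.

By (3), $V$ is covered by $n$ sets, each with $|X|\le n/2$ and $\tilde c(X)\le\beta$. Undirected cut functions satisfy
$$
\tilde c(X\setminus Y)+\tilde c(Y\setminus X)\le\tilde c(X)+\tilde c(Y).
$$
So if two sets of the cover intersect, we can remove the intersection from one of them without increasing its cut value. The sets still cover $V$, and their total size decreases. After at most $n^2$ such operations they are disjoint. Dropping empty sets gives the partition. ∎

All nodes compute the same $\beta$, $r$ and partition.

### 3.3 Tokens

The boundary of the initial partition may be poorly connected to $r$. We repair the partition while constructing routes to $r$. The loop resembles the trimming step in expander decomposition [15].

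A *token* consists of at most $n$ *slots* and a walk in $N$ called its *segment*. Each slot will hold one record and is owned by a node on the segment. The last node of the segment is the token's *home*.

To create the initial tokens, announce all values $\operatorname{need}(v)$. Their sum is at most
$$
\sum_Yc(Y)(1+|Y|)\le2\beta n.
$$
Take the depth-first tour of the spanning tree, which traverses each tree link once in each direction. List $\operatorname{need}(v)$ slots for each node $v$, in order of first visit. Cut this list into blocks of $n$ slots, the last possibly shorter.

Each block is a token. Its segment is the portion of the tour from the first visit of its first owner to the first visit of its last owner. There are at most $2\beta$ tokens. Together, their segments traverse each link at most once in each direction.

Later we also create *personal tokens*. A personal token of $v$ has $n$ slots owned by $v$, and its segment is the single node $v$.

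Each token is *pending*, *routed* or *discarded*, and new tokens are pending. All nodes know the current partition and all tokens. We maintain three invariants, which hold initially.

- **(I1)** Every part has size at most $3n/4$.
- **(I2)** Every node $v$ owns at least $\operatorname{need}(v)$ slots in tokens that are not discarded. Here $\operatorname{need}$ refers to the current partition.
- **(I3)** At most $2\beta$ tokens are pending.

### 3.4 One iteration

Suppose $f\ge1$ tokens are pending. Let $f(X)$ be the number of them whose home is in $X$. Let $j\ge0$ be minimal with $2^j\ge f$.

Every node computes the same integral maximum flow in the following network. Each edge of $H_j$ has capacity 12 times its weight. A new source has an arc of capacity $f(\{v\})$ to each node $v$. The sink is $r$.

**Case A: the flow value is less than $f/2$.** A minimum cut gives a set $Z\subseteq V\setminus\{r\}$ with
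$$
f(V\setminus Z)+12\,\tilde c_j(Z)<f/2.\tag{4}
$$
Then $c_j(Z)\le\tilde c_j(Z)<f/24<2^j$. Lemma 4(2) and (I3) give
$$
c(Z)=c_j(Z)\le\tilde c_j(Z)<\beta/12.
$$
By Lemma 5(2), $|Z|\le3n/4$. We now do three things.

1. Remove the nodes of $Z$ from their parts and make $Z$ a new part.
2. Discard every pending token whose segment lies entirely in $Z$.
3. Give a new personal token to every node incident with a link crossing $Z$. These nodes announce themselves in $O(n)$ rounds.

Invariant (I1) is preserved. For (I2) there are three kinds of nodes.

- An endpoint of a link crossing $Z$ has $n$ new slots, which is enough.
- Any other node of $Z$ has all its neighbors in $Z$, so its need is zero.
- Any other node outside $Z$ loses no slots. Its value of $\operatorname{out}$ is unchanged and its part has not grown, so its need has not increased.

An old pending token that survives has either a home outside $Z$ or a segment that crosses $Z$. At most $2c(Z)$ segments cross $Z$, and there are at most $2c(Z)$ new tokens. By (4), the number of pending tokens is now at most
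$$
f(V\setminus Z)+4c(Z)<f/2.
$$

**Case B: the flow value is at least $f/2$.** At each node $v$, select as many pending tokens with home $v$ as the flow on the source arc to $v$.

We first transfer the flow to the real network. For a piece $P$ in layers $0,\dots,j$, let $\sigma_P(v)$ be the net flow out of $v$ on the edges of $H_P$. These integers sum to zero over $P$. For any set $X$ of nodes of $P$, the quantity $|\sum_{v\in X}\sigma_P(v)|$ is at most 12 times the weight of the cut $X$ in $H_P$. It is therefore at most 36 times the size of that cut in $P$.

By the max-flow min-cut theorem, $P$ has an integral flow with net outflows $\sigma_P$ and at most 36 units on each link. All nodes of $P$ know $P$ and $\sigma_P$, so they compute the same such flow without communication.

Add these flows over all pieces, and regard each unit of flow on a link as a separate directed *channel*. At every $v\ne r$, the number of outgoing channels equals the number of incoming channels plus the number of selected tokens. Node $v$ fixes a bijection from its incoming channels and selected tokens to its outgoing channels.

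Starting from a selected token, follow these bijections until $r$ is reached. By injectivity, no channel is used twice, either by one token or by two. So every such walk does end at $r$. A token whose home is $r$ has the empty walk.

By Lemma 4(1) and $2^j<2f$, the number of channels is at most
$$
36\cdot6\cdot2^jn\le432fn.
$$
Hence at most $f/4$ of the walks are longer than $1728n$, and at least $f/4$ have length at most $1728n$.

Send the identifier of each selected token along its walk for $1728n$ steps. Each step takes $O(1)$ rounds, since a link has at most 36 channels. Node $r$ announces which tokens arrived, and these become routed. The nodes store the bijections for later use.

The partition is unchanged and no token is discarded, so (I1) and (I2) are preserved.

### 3.5 Completing the proof

In both cases at most $3f/4$ tokens remain pending, so (I3) is preserved. Since $f\le24n$, each iteration takes $O(n)$ rounds. After $O(\log n)$ iterations no token is pending. We output $r$ and the final partition.

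When the records are supplied, (I2) lets each node place them in its slots of routed tokens. First pipeline the records along the segments to the homes. A segment has length at most $2n$ and carries at most $n$ records, and different segments share no directed link. This takes $O(n)$ rounds.

Then treat the Case B iterations one after another. For each, stream the contents of the tokens routed in that iteration along their stored walks. These walks share no channel, have length $O(n)$, and carry at most $n$ records each. This takes $O(n)$ rounds per iteration, and $O(n\log n)$ in total. ∎

## 4. Proof of Proposition 3

In this section all paths and distances refer to the digraph known to $r$. Sections 4.1–4.3 also allow arc lengths $(w,1,u)$ with an integer $0\le u\le n$.

### 4.1 Finding a short seed

A *test* starts in a fixed state and reads symbols $x_1,\dots,x_m\in\{0,1\}^{\ell}$ once, in order. It updates its state by an explicit table for each position, and finally accepts or rejects.

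The next lemma is Nisan's method [13], in the form used for algorithmic derandomization by Sivakumar [16]. We include a proof.

**Lemma 6.** Suppose there are at most $M$ tests, each with at most $M$ states, and $m,2^\ell\le M$. Suppose their rejection probabilities on a uniformly random string sum to at most $1/2$. Then one can find, in deterministic time $M^{O(1)}$, a seed of $O(\log^2M)$ bits describing a string that all the tests accept. The string can be decoded in time $M^{O(1)}$ without knowing the tests.

**Proof.** By padding, and doubling $M$, assume that $m$ is a power of two. Let $q$ be the least power of two exceeding $4M^{12}$. Use elements of $\mathbb F_q$ as symbols, with the tests reading only their first $\ell$ bits. For affine maps $g_i:\mathbb F_q\to\mathbb F_q$, define strings by concatenation:
$$
\Gamma_0(x)=x,\qquad\Gamma_i(x)=\Gamma_{i-1}(x)\,\Gamma_{i-1}(g_i(x)).
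$$
Consider a test and a dyadic block $I$ of $2^i$ positions. Let $U_I$ be the transition matrix across $I$ for independent uniform symbols. Let $W_I$ be the transition matrix for the input $\Gamma_i(x)$ with $x$ uniform.

We choose $g_1,g_2,\dots$ in order. Let $I_1,I_2$ be the halves of $I$. Each entry of $W_I-W_{I_1}W_{I_2}$ is a sum, over the middle state, of terms
$$
\Pr_x[x\in X,\ g_i(x)\in Y]-|X||Y|/q^2.
$$
Here $X$ and $Y$ are the sets of arguments for which $\Gamma_{i-1}$ causes the required transitions across $I_1$ and $I_2$. They do not depend on $g_i$.

The values of a uniformly random affine map are uniform and pairwise independent. So for random $g_i$, each term has mean zero and variance at most $1/q$. There are at most $M^5$ terms over all tests, blocks and triples of states. By trying all $q^2$ maps, we find $g_i$ for which their absolute values sum to at most $M^5/\sqrt q$.

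Stochastic matrices have norm 1 in the maximum absolute row sum norm. Since $U_I=U_{I_1}U_{I_2}$,
$$
\|W_I-U_I\|\le\|W_I-W_{I_1}W_{I_2}\|+\|W_{I_1}-U_{I_1}\|+\|W_{I_2}-U_{I_2}\|.
$$
Unroll this inequality and sum over the tests. Replacing the uniform string by $\Gamma_{\log m}(x)$ raises the sum of the rejection probabilities by at most $M^5(\log m)/\sqrt q<1/2$.

So some $x$ passes all tests, and exhaustive search finds it. The seed is $(x,g_1,\dots,g_{\log m})$. ∎

### 4.2 Extending distances through hubs

Each node $v$ stores an *estimate* $e(s,v)$ for every $s$. It is either $\infty$ or the length of an $s$–$v$ walk with fewer than $n$ arcs. Estimates never increase.

A set $A$ is *$g$-exact* if $e(s,v)=d(s,v)$ whenever $s\in A$ and $\operatorname{hop}(s,v)\le g$. A set $B$ is a *$z$-hub set* if, whenever $\operatorname{hop}(u,v)=z$, some shortest $u$–$v$ path meets $B$.

**Observation 7.** Let $B$ be a $z$-hub set, and suppose $z\le g\le\operatorname{hop}(s,v)<\infty$. Then some shortest $s$–$v$ path contains a node $b\in B$ with $g-z\le\operatorname{hop}(s,b)\le g$.

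To see this, take any shortest path. Replace its subpath between positions $g-z$ and $g$ by a shortest path that meets $B$.

**Lemma 8 (relay).** Let $A,B\subseteq V$ be known to all nodes, and let $z\le g$ and $h\le n$. Suppose that $A$ is $g$-exact and that $B$ is an $h$-exact $z$-hub set. Let $\rho\in[2,2L]$ be a power of two, and let $k\ge1$ be minimal with $\rho^k\ge|B|$.

Then there are $k$ seeds of $O(L)$ words each, computable in polynomial time from the digraph and the current estimates, with the following property. If all nodes know the seeds, they can make $A$ $(g+h-z)$-exact in
$$
O\bigl(k\,(\rho(|A|+L)+hL)\bigr)
$$
rounds.

**Proof.** The estimates stay fixed until the end of the procedure.

*Jobs and keys.* A *job* is a pair $(s,b)\in A\times B$. When $e(s,b)$ and $e(b,v)$ are finite, the job's *key* at $v$ is
$$
\kappa_{s,v}(b)=\bigl(e(s,b)+e(b,v),\ \text{hop coordinate of }e(b,v),\ b\bigr).
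$$
Otherwise the key is $\infty$. Keys are compared lexicographically. Node $v$ can compute the key from the message $(s,b,e(s,b))$.

Node $v$ keeps a threshold $\tau(s,v)$, initially $\infty$. It *accepts* the job $(s,b)$ if $\kappa_{s,v}(b)<\tau(s,v)$. Let $C(s,v)$ be the set of $b\in B$ for which there is a $b$–$v$ path with at most $h$ arcs, all of whose nodes accept $(s,b)$.

*Phases.* There are $k$ phases, each divided into steps. Thresholds are fixed during a phase. Put
$$
a=2|A|+24L,\qquad p_j=\rho^{j-k}\quad(0\le j\le k).
$$
Let $\Lambda$ be the least power of two that is at least $\rho a/L$. Then $\Lambda\le2\rho a/L=O(n)$.

The seed of a phase specifies which jobs are *launched*. It gives each launched job a delay $\theta\in\{0,\dots,\Lambda-1\}$. A launched job $(s,b)$ floods its message from $b$ through accepting nodes, to depth $h$, by these rules.

- If $b$ accepts, it is *reached* at step $\theta$.
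- A node reached at step $\theta+i$, with $i<h$, sends the message on its outgoing arcs in that step.
- An accepting recipient that was not reached earlier is reached at step $\theta+i+1$.

Thus a launched job $(s,b)$ reaches $v$ exactly when $b\in C(s,v)$. It does so at step $\theta$ plus an offset that does not depend on the launches or delays of this phase.

At the end of the phase, $v$ sets $\tau(s,v)$ to the least key of a job $(s,b)$ that reached it, if there is one.

*Choosing the seeds.* We maintain the following invariant after phase $j$:
$$
\sum_{s\in A}|C(s,v)|\le a/p_j\qquad\text{for every }v.\tag{5}
$$
It holds for $j=0$ because $|A||B|\le a\rho^k$.

Consider phase $j\ge1$, with the sets $C(s,v)$ as they are at its start. Let $X(s,v)$ count the members of $C(s,v)$ whose key is smaller than the keys of all launched members. We require two conditions.

- **(a)** At most $6L$ jobs reach any one node at any one step.
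- **(b)** $\sum_sX(s,v)\le a/p_j$ for every $v$.

Thresholds only decrease, so the sets $C(s,v)$ only shrink. Every member that remains after the phase is counted by $X(s,v)$. Hence (b) implies (5).

Suppose for the moment that each job is launched with probability $p_j$ and gets a uniform delay, all independently. We use two Chernoff bounds for a sum $S$ of independent indicators with mean $\mu$:
$$
\Pr[S\ge R]\le2^{-R}\ \text{ for }R\ge6\mu,\qquad\Pr[S\le\mu/2]\le\exp(-\mu/8).
$$

For a fixed node and step, the count in (a) is such a sum. By (5) for the previous phase, its mean is at most $p_j(a/p_{j-1})/\Lambda\le L$. So it exceeds $6L$ with probability at most $n^{-6}$. There are $O(n^2)$ pairs of a node and a step.

For (b), fix $v$. For each $s$ in turn, inspect $C(s,v)$ in increasing key order, stopping at the first launched job. The inspections are independent trials with success probability $p_j$. There are at most $|A|\le a/2$ successes and exactly $\sum_sX(s,v)$ failures. Extend the sequence by dummy trials if necessary. If (b) fails at $v$, then the first $a/p_j$ trials contain at most $a/2$ successes. This has probability at most $\exp(-a/8)\le n^{-3}$.

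For large $n$, all these failure probabilities sum to at most $1/2$.

Encode each job's choices by a symbol of $\log(1/p_j)+\log\Lambda=O(L)$ bits, and order the jobs by $s$ and then by $b$. Each instance of (a) is a test that keeps one counter. Each instance of (b) is a test that keeps a running sum and the best launched rank for the current $s$. Lemma 6 applies with $M=n^{O(1)}$. It gives a seed of $O(L)$ words for which (a) and (b) hold.

*Time.* By (a), each step can be carried out in $6L$ rounds. A phase has $\Lambda+h$ steps, so it takes $O(\rho a+hL)$ rounds. This gives the stated bound.

*Output.* After the last phase, $v$ examines the length in the first component of $\tau(s,v)$, if the threshold is finite. It replaces $e(s,v)$ by this length if the length is smaller and has hop coordinate less than $n$.

*Correctness.* Let $s\in A$ and $g<\operatorname{hop}(s,v)\le g+h-z$. Observation 7 gives $b_0\in B$ on a shortest $s$–$v$ path with $\operatorname{hop}(s,b_0)\le g$ and $\operatorname{hop}(b_0,v)\le h$. Both $e(s,b_0)$ and $e(b_0,v)$ are exact.

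Let $b\in B$ minimize $\kappa_{s,v}$. Comparison with $b_0$ shows that
$$
e(s,b)+e(b,v)=d(s,v),
$$
that both summands are exact, and that $\operatorname{hop}(b,v)\le h$. Let $\pi$ be a shortest $b$–$v$ path. We claim that $b$ also minimizes $\kappa_{s,u}$ at every node $u$ of $\pi$.

Since $B$ is $h$-exact, $\kappa_{s,u}(b)=(d(s,u),\operatorname{hop}(b,u),b)$. Suppose that $b'$ has a smaller key at $u$. Its first component cannot be less than $d(s,u)$, so it equals $d(s,u)$, and both $e(s,b')$ and $e(b',u)$ are exact. Therefore
$$
d(s,b')+d(b',u)+d(u,v)=d(s,v).
$$
It follows that $d(b',v)=d(b',u)+d(u,v)$, and so
$$
\operatorname{hop}(b',v)=\operatorname{hop}(b',u)+\operatorname{hop}(u,v)\le\operatorname{hop}(b,u)+\operatorname{hop}(u,v)\le h.
$$
Hence $e(b',v)$ is exact. Passing from $u$ to $v$ then adds the same amounts to the components of the keys of $b$ and $b'$. So $b'$ has a smaller key at $v$, a contradiction. This proves the claim.

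Since $p_k=1$, every job is launched at least once. Consider the first phase that launches $(s,b)$. Every finite threshold for $s$ is then the key of some other job $(s,b')$. By the claim, all nodes of $\pi$ accept $(s,b)$, so the job reaches $v$. The final threshold at $v$ is therefore $\kappa_{s,v}(b)$, and $v$ learns $d(s,v)$. ∎

### 4.3 Computing all distances

Put $h_i=2^iL$, and let $t$ be maximal with $h_t\le n/L^2$.

For each $1\le i\le t$, the coordinator fixes one shortest path for every pair with hop count $h_i$. In any collection of these paths, some node lies on at least an $h_i/n$ fraction. There are at most $n^2$ paths, so the greedy algorithm hits them all with $O((n/h_i)\log n)=O(n/2^i)$ nodes.

Let $S_i$ be the union of these hitting sets for the indices $i,\dots,t$, and let $S_0=V$. Then:

- $S_0\supseteq S_1\supseteq\dots\supseteq S_t$;
- $S_i$ is an $h_i$-hub set of size $O(n/2^i)$;
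- $|S_t|=O(L^3)$.

The network will run the five stages below. Beforehand, the coordinator simulates them on its copy of the digraph and computes the seeds for each relay in turn. There are $O(L)$ relays with $O(L)$ seeds each. It announces all the seeds and, for each node, the last set $S_i$ containing it. This takes $O(n+L^3)=O(n)$ rounds.

**Stage 1.** Run $3L$ iterations of Bellman–Ford from all sources. Each iteration takes $O(n)$ rounds. Now $S_0$ is $3h_0$-exact.

**Stage 2.** For $i=0,\dots,t-1$, apply Lemma 8 twice with
$$
A=S_{i+1},\quad B=S_i,\quad z=h_i,\quad h=3h_i,\quad\rho=2.
$$
By induction $S_i$ is $3h_i$-exact, and hence so is its subset $S_{i+1}$. The two relays make $S_{i+1}$ first $5h_i$-exact and then $7h_i$-exact. In particular it becomes $3h_{i+1}$-exact.

**Stage 3.** For $i=t-1,\dots,0$, apply Lemma 8 with
$$
A=S_i,\quad B=S_{i+1},\quad g=z=h_{i+1},\quad h=h_t,\quad\rho=2.
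$$
The set $S_i$ is $g$-exact by Stages 1 and 2, and $S_{i+1}$ is $h_t$-exact by downward induction. So $S_i$ becomes $h_t$-exact. At the end, $V$ is $h_t$-exact.

**Stage 4.** Announce the $O(L^6)$ estimates between nodes of $S_t$. For each $b\in S_t$, node $v$ computes the minimum of
$$
e(b_0,b_1)+\dots+e(b_{m-1},b_m)+e(b_m,v)
$$
over all $m\ge0$ and all sequences $b=b_0,\dots,b_m$ in $S_t$. This is a local shortest-path computation.

The minimum is at least $d(b,v)$, and equality follows by induction on $\operatorname{hop}(b,v)$. If $\operatorname{hop}(b,v)\le3h_t$, take $m=0$. If it is larger and finite, Observation 7 gives $b_1\in S_t$ on a shortest path with $h_t\le\operatorname{hop}(b,b_1)\le2h_t$. Then $e(b,b_1)$ is exact, and induction applies to $(b_1,v)$. Storing these minima makes $S_t$ $n$-exact.

**Stage 5.** Apply Lemma 8 with $A=V$, $B=S_t$, $g=z=h_t$ and $h=n$. Take $\rho$ to be the least power of two that is at least $L$. Now $V$ is $n$-exact, so every $v$ knows $d(s,v)$ for all $s$.

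**Round count.** Stages 1 and 4 take $O(nL)$ rounds. A relay with index $i$ in Stage 2 or 3 has $k\le L$, and it takes
$$
O\bigl(L(n/2^i+L+h_tL)\bigr)=O(nL/2^i+n)
$$
rounds. These costs sum to $O(nL)$. In Stage 5 we have $k=O(1)$, since $|S_t|=O(L^3)$ and $\rho\ge L$. That stage also takes $O(nL)$ rounds.

### 4.4 First and last arcs

For each node $s$, add a virtual node $s'$, simulated by $s$ and linked to $s$. For each arc $(s,u)$ of weight $w$, add a link $\{s',u\}$ and an arc $(s',u)$ of length $(w,1,u)$. The new network has $2n$ nodes, and each real link simulates at most three of its links. The coordinator knows the new digraph, which has no new cycles.

Run Section 4.3 on this digraph. Let $v\ne s$ be reachable from $s$. The third coordinate of $d(s',v)$ is the least $u$ for which $(s,u)$ begins a shortest $s$–$v$ path. Define $\operatorname{first}(s,v)$ to be this arc. Then $v$ knows both $d(s,v)$ and $\operatorname{first}(s,v)$.

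Repeat the construction on the reversed input digraph. Now $s$ knows $d(s,v)$. It also knows $\operatorname{last}(s,v)$, defined as the arc $(u,v)$ with least $u$ that ends a shortest $s$–$v$ path.

Finally, every node sends its $2n$ distances to all its neighbors, in $O(n)$ rounds. From these, $s$ computes $\operatorname{first}(s,v)$ and $v$ computes $\operatorname{last}(s,v)$ by the same rules. This is a full solution. Proposition 3 is proved, and with it Theorem 1. ∎

## 5. Hop-bounded distances

Theorem 1 covers the APSP and $k$-source problems in parts (ii) and (iii) of Theorem 1.1 of [1]. It also computes $\operatorname{hop}(s,v)$, so it identifies the pairs that have a true shortest path with at most $h$ arcs.

Part (i) of that theorem states a bound of $2\sqrt{\Delta kh}+k+h$ rounds for $h$-hop shortest paths from $k$ sources. Read literally, this asks for the minimum weight over all paths with at most $h$ arcs. That problem has no near-linear algorithm.

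**Proposition 9.** Computing these hop-bounded distances deterministically requires $\Omega(n^2/\log n)$ rounds in the worst case, even when all weights and finite distances are nonnegative integers at most $n$.

**Proof.** Let $n=3q$ and $h=q+1$. Take a path of zero-weight arcs
$$
a_q\to\dots\to a_1\to b_1\to\dots\to b_q.
$$
Add $q$ sources. Each source $s$ has an arc to each $a_i$, of weight $2(q-i)+x_{s,i}$, where $x_{s,i}\in\{0,1\}$. The network is the underlying undirected graph.

The $s$–$b_j$ path that enters at $a_i$ has $i+j$ arcs, and its weight strictly decreases with $i$. So the $h$-hop distance from $s$ to $b_j$ is $2(j-1)+x_{s,q+1-j}$.

The outputs of $b_1,\dots,b_q$ therefore determine all $q^2$ bits $x_{s,i}$. These bits must cross the single link $\{a_1,b_1\}$, which carries $O(\log n)$ bits per round. ∎

On these instances the expression in part (i) is $O(n^{3/2})$. That statement can therefore hold only under a weaker output requirement, such as the consistent $h$-hop trees used in [2, 3].

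Two questions remain open: whether $O(n)$ rounds suffice for weighted APSP, and whether a deterministic near-linear bound is possible with broadcast-only or one-way links.

## References

1. U. Agarwal, V. Ramachandran. A deterministic distributed algorithm for weighted all pairs shortest paths through pipelining. arXiv:1807.08824, 2018.
2. U. Agarwal, V. Ramachandran. Distributed weighted all pairs shortest paths through pipelining. IPDPS 2019.
3. U. Agarwal, V. Ramachandran. Faster deterministic all pairs shortest paths in Congest model. SPAA 2020. arXiv:2005.09588.
4. U. Agarwal, V. Ramachandran, V. King, M. Pontecorvi. A deterministic distributed algorithm for exact weighted all-pairs shortest paths in $\tilde O(n^{3/2})$ rounds. PODC 2018. arXiv:1804.05441.
5. J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput. 41(6), 2012.
6. A. Bernstein, D. Nanongkai. Distributed exact weighted all-pairs shortest paths in near-linear time. STOC 2019. arXiv:1811.03337.
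7. K. Censor-Hillel, S. Khoury, A. Paz. Quadratic and near-quadratic lower bounds for the CONGEST model. DISC 2017. arXiv:1705.05646.
8. M. Ghaffari, A. Trygub. A near-optimal low-energy deterministic distributed SSSP with ramifications on congestion and APSP. PODC 2024. arXiv:2409.15470.
9. A. Hayrapetyan, D. Kempe, M. Pál, Z. Svitkina. Unbalanced graph cuts. ESA 2005.
10. C.-C. Huang, D. Nanongkai, T. Saranurak. Distributed exact weighted all-pairs shortest paths in $\tilde O(n^{5/4})$ rounds. FOCS 2017. arXiv:1708.03903.
11. F. T. Leighton, B. Maggs, S. Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. Combinatorica 14, 1994.
12. H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. Algorithmica 7, 1992.
13. N. Nisan. RL ⊆ SC. Computational Complexity 4, 1994.
14. D. Peleg. *Distributed Computing: A Locality-Sensitive Approach.* SIAM, 2000.
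15. T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
16. D. Sivakumar. Algorithmic derandomization via complexity theory. STOC 2002.
17. Z. Svitkina, É. Tardos. Min-max multiway cut. APPROX 2004.
18. J. Ullman, M. Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J. Comput. 20(1), 1991.
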